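\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\occ}{\operatorname{occ}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\sn}[1]{\|#1\|_{*}}

\begin{document}

\title[Rigidity of random groups]{Quasi-isometric rigidity of random groups at positive density}
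\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every sufficiently small positive density, with probability tending to one, each quasi-isometry of a random group lies at bounded distance from a left translation. Hence such a group is the full quasi-M\"obius group of its Menger boundary, and any group quasi-isometric to it maps with finite kernel onto one of its finite index subgroups. The proof shows that, for $p$ slightly above a critical exponent, the norm of an $\ell_p$-cohomology class is controlled by the topology of its boundary values. It requires no Loewner structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Background}
The quasi-isometries of a non-elementary hyperbolic group $\Gamma$, taken up to bounded distance, form a group $\QI(\Gamma)$. It is also the group of quasi-M\"obius homeomorphisms of $\partial\Gamma$ \cite{Pau}. The classical rigidity theorems for $\QI(\Gamma)$ use special features of the boundary. For quaternionic hyperbolic spaces \cite{Pa} and Fuchsian buildings \cite{BP,Xie}, the boundary has an explicit Loewner metric, in which maps can be differentiated. In the examples of \cite{KK} it is rigid for topological reasons.

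Neither feature is available for the random groups of Gromov \cite[9.B]{Gr}. Their boundaries are Menger curves \cite{DGP}, and are not known to be Loewner. Bourdon and Kleiner \cite{BK2} point to generic groups as a case where rigidity has to come from analytic invariants, and they develop $\ell_p$-cohomology as a tool that does not depend on the Loewner property. Building on their bounds for polygonal complexes, Mackay \cite{Ma} determined the conformal dimension at low density up to a bounded factor. See \cite{Fr,Op} for higher densities. These estimates separate some quasi-isometry classes, but they do not describe the quasi-isometries of any one group. For isomorphisms, rigidity is known when the number of relators is fixed \cite{KSS,Ka}. In this paper we determine $\QI(\Gamma)$ at small positive densities.

\subsection*{Setup}
Fix $m\ge2$ and $d>0$. A \emph{random group at density $d$} has $m$ generators and $N=\lfloor(2m-1)^{d\ell}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length $\ell$. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$. We write $X$ for the Cayley complex, and call its $2$-cells \emph{polygons}.

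\subsection*{Rigidity}

\begin{theorem}[Section \ref{s-rigidity}]\label{main}
There is a $d_0>0$ with the following property. For all $m\ge2$ and $0<d<d_0$, a.a.s.\ every quasi-isometry of a random group $\Gamma$ at density $d$ is at bounded distance from a unique left translation. The bound depends only on $\Gamma$ and the quasi-isometry constants.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Gamma$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Every finitely generated group quasi-isometric to $\Gamma$ has a homomorphism to $\Gamma$ with finite kernel and finite index image.
\item Every quasi-M\"obius homeomorphism of $\partial\Gamma$, and every isomorphism between finite index subgroups of $\Gamma$, is induced by an element of $\Gamma$.
\item Two such groups, with any parameters, are quasi-isometric only if they are isomorphic.
\end{enumerate}
\end{corollary}

Since $\chi(\Gamma)=1-m+N$, it follows that random groups with the same $m$ and $\ell$ and with different densities below $d_0$ are a.a.s.\ not quasi-isometric; compare \cite[IV.b]{Ol}. Our $d_0$ is very small and we do not compute it. We make no claim about larger densities.

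\subsection*{Cohomology near the critical exponent}
A class in $\ell_pH^1(X)$ is represented by a function $f$ on the vertices with finite $p$-energy $E(f)$. A quasi-isometry distorts the energy by a factor that depends on its constants. Our main analytic result removes this dependence. Put $K=2N\ell$, and let $Q$ be the critical exponent of the combinatorial modulus (Proposition \ref{critical}).

\begin{theorem}[Theorem \ref{uniform}]
Let $p>Q$ be close enough to $Q$. For every bounded $f$ of finite energy and every quasi-isometry $F$, the class of $f\circ F$ has a representative of energy at most $K^{O(1)}E(f)$, the exponent being an absolute constant.
\end{theorem}

Here is the idea. Far from a base point, each polygon $P$ corresponds to a long thin tube in $\partial X$. An infinite $2$-cycle through $P$ must run along this tube. One therefore expects that the values of $f$ at infinity on such a cycle vary at least as much as $f$ varies along $P$. These values are carried along unchanged by quasi-isometries. An averaging argument bounds the norm of the class by the variations along polygons, and so by an invariant quantity.

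The expectation fails when the cycle runs inside a thin set on which $f$ differs from its values nearby. We call this a \emph{filament}. A direct estimate of filaments loses a factor comparable to $p$, which is too much, since at positive density $Q$ grows linearly with $\ell$. We show instead that removing a filament saves an amount of energy which blows up as $p\downarrow Q$. This rests on a Sobolev inequality at the critical exponent (Theorem \ref{sobolev}). A second use of that inequality shows that quasi-isometries permute the polygons.

Several ingredients are adapted from other settings. The tubes are analogues of the elementary polygonal complexes of \cite{BK2,Ma}, and Proposition \ref{critical} is a version of the submultiplicativity argument in \cite{BK1}. The invariant quantity resembles total persistence \cite{CEHM}. The removal of filaments combines De Giorgi's iteration \cite{DG} with the idea behind Cheeger's asymptotic harmonicity \cite{Ch}. Counting words readable in a small graph goes back to \cite{AO}, and recovering edges from minimal cuts is in the spirit of \cite{CM}.

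\subsection*{Organization of the paper}
Section \ref{s-prelim} describes the geometry of $X$. Section \ref{s-cycles} reduces Theorem \ref{main} to a statement about $2$-cycles. Sections \ref{s-smooth} and \ref{s-mod} introduce a smoothing operator and the modulus. The Sobolev inequality is proved in Section \ref{s-sob} and applied to filaments in Section \ref{s-fil}. Sections \ref{s-action} and \ref{s-rigidity} contain the applications to quasi-isometries.

\section{Preliminaries}\label{s-prelim}

We fix the parameters, list the generic properties that we need, and decompose $X$ into layers.

\subsection*{Conventions}
Put $q=2m-1$, $n=1/d$, $\kappa=K/2m$, $\eta=10^{-4}$, and
$$s=\lceil3\log_qK\rceil,\qquad R=\lfloor\tfrac1{10}\log_qK\rfloor,\qquad r=\lfloor\eta\log_qK\rfloor .$$
These three lengths are comparable to $\ell/n$. Define $p_-<p_+<p_1$ by
$$K^{1/p_-}=n^{1+6\eta},\qquad K^{1/p_+}=n^{0.99},\qquad K^{1/p_1}=n^{1/25}.$$
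All exponents $p$ lie in $[p_-,p_1]$. Note that $p_1\le26p_-$.

The constants implicit in an exponent $K^{O(\cdot)}$ are absolute. We choose an integer $D$ large compared to them, and put $\lambda=2^{-1/(52D)}$. The letter $C$ denotes constants depending only on $D$. We take $n$ large in terms of $D$, and then $\ell$ large in terms of $m$ and $n$. Thus $C^p\le K^\eta$ and $n^p=K^{O(1)}$, and any factor polynomial in $\ell$ is at most $\min(K^\eta,2^p)$. Constants $C_\Gamma$ may depend on the presentation, and constants $C_F$ also on the quasi-isometry constants of a map $F$. None of them depends on $p$.

\subsection*{Random presentations}
The relators and their inverses have $K$ cyclic permutations. For a reduced word $w$, let $\occ(w)$ be the number of those beginning with $w$.

\begin{lemma}\label{generic}
The following hold a.a.s.
\begin{itemize}
\item[(R1)] $\occ(w)\le1$ if $|w|=s$.
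\item[(R2)] $0.99\le\occ(w)/(\kappa q^{1-|w|})\le1.01$ if $1\le|w|\le3R$.
\item[(R3)] For distinct generators $a,b$, we have $\occ(a)\ne\occ(b)$, and $\occ(a^2b)$ differs from $\occ(a^2b^{-1})$, $\occ(a^{-2}b)$ and $\occ(a^{-2}b^{-1})$.
\item[(R4)] Let at most $\exp(K^{1/2})$ sets $\mathcal A$ of cyclically reduced words of length $\ell$ be given in advance. The number of relators in each $\mathcal A$ differs from $N\PP(\mathcal A)$ by at most $\frac12N\PP(\mathcal A)+K^{0.6}$.
\end{itemize}
\end{lemma}

\begin{proof}
Two given cyclic permutations share their first $s$ letters with probability $O(q^{-s})$, and $K^2q^{-s}\to0$. This gives (R1). In (R2), $\occ(w)$ is a sum of $N$ independent variables bounded by $2\ell$, with total mean $(1+o(1))\kappa q^{1-|w|}\ge K^{2/3}$. So (R2) and (R4) follow from Bernstein's inequality and a union bound.

For (R3), consider the pairs of words $\{b^2a^2b^2,\,b^6\}$ and $\{b^{-2}a^2b^2,\,b^{-2}ab^3\}$. Fix one pair. The number of relators beginning with one of its two words tends to infinity in probability. Conditionally on everything else, the choices between the two words are independent and fair. Each difference in (R3) changes by a fixed nonzero amount under a switch: use the second pair for $a^{-2}b^{-1}$, and the first otherwise. So it vanishes with probability $o(1)$.
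\end{proof}

We assume (R1)--(R4) from now on. The sets $\mathcal A$ are specified in Section \ref{s-sob}. By (R1) the presentation is $C'(1/30)$, without proper powers. So $\Gamma$ is torsion-free and hyperbolic, $X$ is contractible, and polygons are embedded. Greendlinger's lemma says that a nontrivial reduced closed path follows some polygon for more than $9\ell/10$ consecutive edges \cite[Ch.~V]{LS}. In particular, balls of radius $\ell/3$ in $X^{(1)}$ are trees. A reduced path labelled $w$ lies in exactly $\occ(w)$ polygons, and a polygon meets at most $K^2$ polygons. We write $|x-y|$ for the distance in $X^{(1)}$ and $[x,y]$ for a geodesic.

\subsection*{Layers}
Let the \emph{base} $Y_0$ be a vertex or a polygon. Let $Y_{j+1}$ be the union of the polygons meeting $Y_j$. The \emph{generation} of a cell is the least $j$ such that it lies in $Y_j$. Let $L_j$ be the graph spanned by the vertices of generation $j$. A \emph{hair} of $Y_j$ is an edge with exactly one endpoint in $Y_j$.

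\begin{lemma}\label{layers}
\begin{enumerate}
\item A reduced path with endpoints in $Y_j$, which follows no polygon for more than $4\ell/5$ consecutive edges, lies in $Y_j$.
\item A polygon $P$ of generation $j+1$ meets $Y_j$ in an arc $\alpha(P)\subset L_j$ of length at most $2s$, possibly a vertex.
\item Call the rest of $\partial P$ its \emph{outer arc}. Call the distance along it to $\alpha(P)$ the \emph{depth}, and the part of depth $\ge s$ the \emph{middle arc}. The middle arc meets no other polygon of $Y_{j+1}$. The vertices of depth $\le s$ in $L_{j+1}$ form disjoint rooted trees, one for each hair of $Y_j$, which we call \emph{hair trees}.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that polygons not contained in $Y_j$ meet it in arcs of length at most $2s$. This holds for $j=0$ by (R1).

If (1) fails, there is a nontrivial such path with no edge in $Y_j$. Close it by a shortest path in $Y_j$, and apply Greendlinger's lemma. The resulting polygon is not in $Y_j$, since the closing path is shortest. It therefore follows the given path for more than $9\ell/10-2s$ edges, a contradiction. If $P\cap Y_j$ were disconnected, the shortest complementary arc would contradict (1). This proves (2).

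Suppose two polygons of generation $j+1$ share a vertex $x\notin Y_j$. Take their shortest boundary paths from $x$ to $Y_j$, and reduce the concatenation. By (1) the result is trivial. So the two paths coincide and have length less than $s$, which proves (3).

Finally, a polygon not contained in $Y_{j+1}$ meets it in reduced paths of $L_{j+1}$ that contain no middle arc. By (3), each is a union of two paths lying in polygons of $Y_{j+1}$. So it has length at most $2s$, and the induction continues.
\end{proof}

The \emph{height} of a vertex is its distance to $Y_0$. By Lemma \ref{layers}, a geodesic from the outer arc of $P$ to $Y_0$ follows $\partial P$ to one end of $\alpha(P)$. Choose at each vertex outside $Y_0$ a \emph{descending} edge, along which the height drops. Traversed backwards, this edge is \emph{ascending}. On each outer arc exactly one edge is left over. It lies within $s+1$ of the midpoint, and we call it the \emph{summit}. We say that $y$ is \emph{above} $x$ if an ascending path, possibly trivial, leads from $x$ to $y$. We record three facts.
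\begin{itemize}
\item[(G1)] If $|x-y|\le3R$, the generations of $x$ and $y$ differ by at most $1$.
\item[(G2)] Distinct summits are more than $\ell/5$ apart.
\item[(G3)] If $y$ is above $x$ and $|x-y|\ge R$, no vertex within $r$ of $y$ has smaller generation than $x$.
\end{itemize}
Fact (G1) holds because $[x,y]$ lies in a polygon, by (R2). For (G2), a geodesic between two summits stays in the first $Y_j$ containing both, so it must follow a middle arc from its summit to one end. For (G3), a path of length $\le r$ from $y$ to an earlier $Y_j$, together with the descending path from $y$ to $Y_j$, would contradict Lemma \ref{layers}(1).

\subsection*{Tubes}
An arc of $P$ is \emph{deep} if it lies at depth $\ge10s$. When $Y_0=P$, every arc of length $\le\ell-20s$ counts as deep. A \emph{standard arc} is a deep arc made of $20s$ edges. The two vertices of depth $50s$ are the \emph{marks} of $P$. The \emph{exit} of $P$ is the standard arc between depths $10s$ and $30s$, at the beginning of the outer arc for the orientation given by the relator.

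Retract $Y_{j+1}^{(1)}$ onto $Y_j^{(1)}$ by mapping each exit affinely onto $\alpha(P)$, and the rest of the outer arc to the two ends of $\alpha(P)$. Composing these maps gives $1$-Lipschitz \emph{projections} $\pi_j:X^{(1)}\to Y_j^{(1)}$. They shrink by a factor at least $10^i$ the edges whose endpoints have generation $\ge j+i$. So the descending path from $y$ reaches $Y_j$ within $3s$ of $\pi_j(y)$.

Let $P$ have generation $j$. The \emph{tube} of a deep arc $J\subset P$ is $U(J)=\pi_j^{-1}(J)$. Let $U(P)$ be the set of vertices projecting to the part of $P$ of depth $\ge5s$. These sets are disjoint for polygons of the same generation. When $P$ is understood, $i(\cdot)$ denotes the generation minus $j$.

\begin{lemma}\label{intrinsic}
The tube $U(J)$, with its projection to $J$ and the function $i(\cdot)$, is the same as for the base $Y_0=P$.
\end{lemma}

\begin{proof}
Let $J_i$ be $J$ prolonged by $3s10^{-i}$ at both ends. We show by induction that the two constructions agree on points with $i(\cdot)\le i$ that project to $J_i$. Suppose that, in one of them, a point with $i(\cdot)=i+1$ projects to $J_{i+1}$. It lies on a polygon $P'$ such that $\alpha(P')$ projects into $J_i$, at distance more than $s10^{-i}/2$ from its ends. By induction $\alpha(P')$ lies in the $i$-th layer of the other construction. The two adjacent edges of $P'$ do not lie in its $i$-th subcomplex, since they would project to $J_i$. So $P'$ has the same attaching arc and the same exit in both.
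\end{proof}

\section{Cycles and automorphisms}\label{s-cycles}

In this section we show that a quasi-isometry which permutes the polygons, in a homological sense, is close to a translation.

Let $\cZ$ be the space of possibly infinite $2$-cycles of $X$ with coefficients in $\mathbb F_2$. We view its elements as sets of polygons. A finite set $c$ of polygons defines the \emph{functional} $\zeta\mapsto|c\cap\zeta|\bmod2$ on $\cZ$. We write $[P]$ when $c=\{P\}$. If the functional vanishes, $c$ is a \emph{relation}. By linear algebra, the relations are the coboundaries $\delta\omega$ of finitely supported $1$-cochains. An example is the \emph{star} of an edge, that is, the set of polygons containing it.

Let $F$ be a quasi-isometry of the vertex set, with quasi-inverse $\bar F$. Send edges to geodesics, and polygons to the unique finite $2$-chains with the right boundary. This gives a map $F_*:\cZ\to\cZ$, and a dual map $F^*$ on functionals. There is a bounded chain homotopy from $\bar FF$ to the identity, and $X$ has no $3$-cells. So $\bar F_*$ is inverse to $F_*$.

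\subsection*{Small relations}
Let $Y_0$ be a vertex and $j\ge1$. A \emph{patch} of $L_j$ is either a component of its part of depth $\le3s$, or a subarc of length $2s$ of a middle arc. Patches are trees.

\begin{lemma}\label{bunch}
Colour the hairs of $Y_j$ issuing from a patch $V$ with two colours, using both. Then there are at least $0.55\kappa$ polygons $P$ of generation $j+1$, with a common vertex, such that $\alpha(P)\subset V$ and the two hairs of $P$ have different colours.
\end{lemma}

\begin{proof}
We count with (R2). Suppose $V$ is a subarc of a middle arc, so that each vertex carries $q-1$ hairs. If both colours occur at a vertex $v$, use the polygons joining a hair at $v$ to a hair at $v$ or at a fixed neighbour. There are at least $0.99\kappa\big(\frac{q-2}q+\frac{q-1}{q^2}\big)\ge0.55\kappa$ suitable ones. Otherwise, some three consecutive vertices do not all carry the same colour. This gives at least $0.99\kappa(q-1)^2(q^{-2}+q^{-3})\ge0.55\kappa$ suitable polygons through the middle one.

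Now let $V$ be of the first kind. We may assume that each of its arcs between depths $s$ and $3s$ carries one colour. Choose $v\in V$, farthest from the root, such that both colours occur at or beyond $v$. It has depth less than $s$, and each of its $q$ non-descending edges leads to a single colour. A polygon through two of these edges has generation $j+1$. Its attaching arc extends less than $s$ on each side of $v$, so it lies in $V$. At least $q-1$ pairs of edges have different colours, and they give at least $0.99\kappa(q-1)/q$ polygons.
\end{proof}

\begin{proposition}\label{relations}
For any base vertex, a nonempty relation $c$ contains at least $0.55\kappa$ polygons that have a common vertex and are of the largest generation occurring in $c$. The nonempty relations with at most $1.01\kappa$ elements are exactly the stars.
\end{proposition}

\begin{proof}
Let $E_j$ consist of the edges of $L_j$ and the hairs of $Y_j$. Write $c=\delta\omega$ so that the largest $j$ with $\omega|_{E_j}\ne0$ is as small as possible. Then $c$ has no polygon of generation greater than $j+1$.

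Suppose $j\ge1$. Colour the hairs of each patch by integrating $\omega$ from a fixed vertex of the patch. If every patch has one colour, let $\phi(v)$, for $v\in L_j$, be the integral of $\omega$ from $v$ through a hair of any patch containing $v$. It is well defined, because a vertex lying in two patches carries hairs itself. Extend $\phi$ by zero. Then $\omega+\delta\phi$ vanishes on $E_j,E_{j+1},\dots$, a contradiction. So Lemma \ref{bunch} applies, and its polygons belong to $c$.

If $j=0$, then $\omega$ is a set of $a$ edges at $Y_0$ with $1\le a\le q$, and $|c|\ge0.99\kappa\,a(q+1-a)/q$. This proves the first assertion.

Let $|c|\le1.01\kappa$, and take the common vertex just found as a new base. Then $j=0$, since otherwise $c$ has $0.55\kappa$ further polygons. The last inequality forces $a\in\{1,q\}$, so $c$ is a star. The converse is (R2).
\end{proof}

In particular, the $[P]$ are nonzero and distinct, and those of pairwise disjoint polygons are independent. Hence every set $\mathcal P$ of polygons satisfies
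\begin{equation}\label{rank}
|\mathcal P|\le K^2\dim\operatorname{span}\{[P]:P\in\mathcal P\}.
\end{equation}

\begin{proposition}\label{permute}
If $F^*$ permutes the functionals $[P]$, then $F$ is within distance $C_F$ of a left translation.
\end{proposition}

\begin{proof}
Define $\phi$ by $F^*[\phi(P)]=[P]$. It preserves relations, so it permutes the stars. By (R2) and Lemma \ref{layers}(2), the stars of adjacent edges share between $0.99\kappa/q$ and $1.01\kappa/q$ polygons, and those of non-adjacent edges share at most $1.01\kappa/q^2$. So $\phi$ permutes the edges and preserves their adjacency. As $X^{(1)}$ has no triangles, $\phi$ comes from an automorphism of $X$.

An automorphism preserves the number of polygons containing a path. By (R3) it preserves edge labels up to inversion. It then sends a path labelled $a^2b$ to one labelled $a^{\pm2}b^{\pm1}$, and (R3) forces both signs to be positive. So it is a left translation.

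The functional $F^*[\phi(P)]$ is given by a set $c$ of polygons, of diameter at most $C_F$, whose images lie within $C_F$ of $\phi(P)$. If $P\notin c$, then $c\cup\{P\}$ is a relation. Take a base vertex on $c$. By Proposition \ref{relations}, $P$ is not alone in the largest generation. So $P$ is within $C_F$ of $c$.
\end{proof}

\subsection*{Values at infinity}
Our functions are defined on vertices, with values in $\R$ or $\TT=\R/\mathbb Z$. Suppose that $f$ is bounded and that its increments along edges tend to $0$ at infinity. Write $f\sim f'$ if $f-f'\to0$. For $\zeta\in\cZ$, let $A_f(\zeta)$ be the set of limits of $f$ along sequences of vertices of $\zeta$ tending to infinity.

If $f$ is $\TT$-valued, choose a real $1$-cochain $\omega$, tending to $0$, with $\omega\equiv\delta f$ modulo $1$. Then $\delta\omega$ is integral and finitely supported. Modulo $2$ it defines the \emph{winding functional} $w_f$. Another choice of $\omega$, or of $f'\sim f$, changes $\omega$ by an exact cochain and a finitely supported integral one. So $w_f(\zeta)$, like $A_f(\zeta)$, depends only on the restriction of $f$ to $\zeta$, up to $\sim$. Directly from the definitions,
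\begin{equation}\label{natural}
A_f(F_*\zeta)\subset A_{f\circ F}(\zeta),\qquad w_{f\circ F}=F^*w_f .
\end{equation}

\section{A smoothing operator}\label{s-smooth}

We now bound the gradient of a smoothed function by the variation of the original function along polygons.

A \emph{step} is a pair of distinct vertices at distance at most $r$. The \emph{energy} $E(f)$ is the sum of $|f(x)-f(y)|^p$ over the steps. Let $\nabla f(x)$ be the largest increment of $f$ on a step at $x$. For a polygon $P\ne Y_0$ with marks $z_1,z_2$, put
$$\Delta_f(P)=|f(z_1)-f(z_2)|,\qquad G_f(P)=\Big(\sum_{y\in U(P)}\lambda^{p\,i(y)}\,\nabla f(y)^p\Big)^{1/p}.$$

Let $\Omega$ be a set of vertices and $\Omega^+$ its $r$-neighbourhood. We call $\Omega$ \emph{saturated} if it contains every vertex above a vertex of $\Omega$, and every vertex lying above a vertex of $\Omega^+$ at distance $\ge R$ from it. A polygon $P$ \emph{belongs to} $\Omega$ if its middle arc does, and then $U(P)\subset\Omega$. For functions on the vertices or polygons of $\Omega$, let $\|\cdot\|$ be the $\ell_p$-norm. Let $\sn{\cdot}$ be the supremum over $j$ of the $\ell_p$-norm on generation $j$. Unless stated otherwise, $\Omega$ is the set of all vertices, and then $\|\nabla f\|^p\le2E(f)\le K\|\nabla f\|^p$.

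All statements in the rest of this section hold for both norms, for any saturated $\Omega$, and for $f$ defined on $\Omega^+$. The first is
\begin{equation}\label{Gbound}
\|G_f\|\le C\|\nabla f\|,
\end{equation}
which holds because a vertex lies in at most one $U(P)$ in each generation.

Fix two generators $a\ne b$. Let $\cD(x)$ be the set of endpoints of the ascending paths of length $R$ from $x$ whose letters in positions $r+1,\dots,2r+1$ spell $ba^r$. We discard an endpoint if a summit within $\ell/10$ of $x$ has an end above it. There is at most one such summit, by (G2). So $|\cD(x)|\ge c_mq^{R-r}$, with $c_m>0$ depending only on $m$. The sets $\cD(x)$ are disjoint.

\begin{lemma}\label{pairs}
Let $|x-y|\le r$, and let $x'\in\cD(x)$ and $y'\in\cD(y)$ be distinct. If a polygon $P$ contains $[x',y']$, then $[x',y']$ meets $\alpha(P)$, and every other vertex of $P$ is above $x'$ or $y'$.
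\end{lemma}

\begin{proof}
The geodesic $[x',y']$ leaves $x'$ by the descending edge. Otherwise $y'$ would be above $x'$ at a distance $k\in[1,r]$. Then $y$ would be the $k$-th vertex after $x$ on $[x,x']$, and the letter in position $r+1+k$ of $[x,x']$ would be both $a$ and $b$. The same holds at $y'$. So the height has a local minimum on $\partial P$ inside $[x',y']$, and such a minimum lies in $\alpha(P)$.

Beyond $x'$, the boundary of $P$ ascends until it meets a summit. This summit is not in $\alpha(P)$, by the definition of $\cD(x)$, so it is the summit of $P$. The same holds beyond $y'$.
\end{proof}

Let $\Delta(x,y)^p$ be the mean of $|f(x')-f(y')|^p$ over $\cD(x)\times\cD(y)$. Define $Sf(x)=f(x^*)$, where $x^*\in\cD(x)$ minimizes the mean of $|f(x^*)-f(x')|^p$ over $x'\in\cD(x)$. Minkowski's inequality gives
\begin{equation}\label{three}
|Sf(x)-Sf(y)|\le\Delta(x,x)+\Delta(x,y)+\Delta(y,y).
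\end{equation}
Note that $S^kf(x)$ is a value of $f$ at a vertex above $x$, and that $S^kf\sim f$ when $\nabla f\to0$. A vertex lies on at most $R+1$ of the paths $[x,x^*]$, so $\|Sf-f\|\le C\|\nabla f\|$.

\begin{proposition}\label{smooth}
Let $\cU$ be a set of polygons such that each geodesic $[x',y']$ in Lemma \ref{pairs} lies in at least $K^{1-\epsilon}q^{-|x'-y'|}$ members of $\cU$. Then
$$\|\nabla Sf\|\le CK^{-0.09/p}\,\|\nabla f\|+CK^{(\epsilon+4\eta-1)/p}\,\|\Delta_f1_{\cU}\|.$$
By (R2), this applies to the set of all polygons with $\epsilon=\eta$.
\end{proposition}

\begin{proof}
Choose $(x',y')$ uniformly and, if $x'\ne y'$, choose $P\in\cU$ uniformly among those containing $[x',y']$. By Lemma \ref{pairs}, $P$ belongs to $\Omega$. Its marks are reached from $x'$ and $y'$ by ascending paths of length at most $53s$. So $|f(x')-f(y')|\le\Delta_f(P)+C\max\nabla f$, the maximum being over these two paths. Insert this in \eqref{three}, take $p$-th powers, and sum over $x$.

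A given vertex lies on such a path for at most $\ell$ choices of $x'$, and $x'$ determines $x$. So its total coefficient is at most $q^{2r-R}$ times a polynomial in $\ell$, apart from a factor $C^p$. A given polygon contains at most $\ell^2$ pairs $(x',y')$, and each pair determines $(x,y)$. We have $|x'-y'|\le2R+r$. If $x=y$, then $|x'-y'|\le2R$, and the term $\Delta(y,y)$ is used at most $2q^r$ times. So the total coefficient of the polygon is at most $q^{3r}K^{\epsilon-1}$, up to the same factors. By (G1) all generations involved differ by at most $3$, so the estimate also holds for $\sn\cdot$.
\end{proof}

We will iterate $S$ as follows.

\begin{lemma}\label{iterate}
There is a constant $C_1$ with the following property. Let $\|\nabla f\|<\infty$ and $b>0$. Suppose that $\|\nabla Sf'\|\le\frac14\|\nabla f'\|+b$ for every $f'=S^kf$ with $\|f'-f\|\le C_1\|\nabla f\|$. Then one such $f'$ has $\|\nabla f'\|\le4b$.
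\end{lemma}

\begin{proof}
As long as $\|\nabla f'\|>4b$, each application of $S$ halves this norm. So the displacements are bounded by a geometric series.
\end{proof}

\section{Combinatorial modulus}\label{s-mod}

This section locates the critical exponent, and bounds the modulus of the paths along which a function is far from its typical value.

\subsection*{Crossings}
A \emph{chain} is a finite sequence of vertices $x_0,x_1,\dots$ in which consecutive terms form steps. Let $F$ be a quasi-isometry, the identity unless specified. A chain defines a path $\gamma$ which runs at constant speed along a fixed geodesic from $F(x_k)$ to $F(x_{k+1})$ during the time $[k,k+1]$. A \emph{weight} $\rho\ge0$ on the steps has \emph{mass} $\sum\rho^p$. It assigns a \emph{cost} to time intervals, at the rate $\rho(x_kx_{k+1})$ on $[k,k+1]$.

A \emph{crossing} of a deep arc $J$ is a time interval of a chain during which the projection of $\gamma$ runs inside $J$ from one end to the other. Its \emph{vertices} are the $x_k$ with $k$ in the interval. It \emph{touches} $J$ if $\gamma$ meets $J$ during the interval. The \emph{modulus} of a family of crossings is the infimal mass of a weight giving each of them cost at least $1$. It is subadditive, since one may take the supremum of weights.

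Let $\Mod(J)$ be the modulus of all crossings of $J$, and let $M=M_p$ be its maximum over standard arcs. By Lemma \ref{intrinsic} these numbers do not depend on the base. The maximum is over finitely many $\Gamma$-orbits.

A \emph{child} of $J$ is a polygon of the next generation whose attaching arc meets $J$. The \emph{descendants} of $J$ are its children, the children of their exits, and so on. Each has a unique parent, and they all project within $2s$ of $J$.

\begin{lemma}\label{cross}
Let $\sigma$ be a crossing of $J$ which does not touch $J$.
\begin{enumerate}
\item If $|J|>4s$, then $\sigma$ contains a crossing of the maximal deep arc of a child, and hence of its exit.
\item In any case, $\sigma$ contains a crossing of the exit of a child, or of a subarc of length $5|J|$ of such an exit.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ have generation $j$, and project $\sigma$ to a path in $L_{j+1}$. If this path traverses no middle arc, it visits at most one hair tree, and its projection to $J$ moves by at most $4s$. If it traverses no exit, its net displacement in $J$ comes from an initial and a final portion, each inside one exit. One of them accounts for at least $|J|/2$, and exits are shrunk by a factor at least $10$.
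\end{proof}

When $F$ is the identity and $|J|>4s$, a crossing that touches $J$ contains a whole step with an endpoint within $r$ of $J$. So such crossings have modulus at most $K$.

\begin{proposition}\label{critical}
There is a $Q\in[p_-,p_+)$ such that $M_p<\infty$ for $p>Q$, and $M_p\to\infty$ as $p\downarrow Q$.
\end{proposition}

\begin{proof}
We use the following criterion. Suppose that for each standard arc $J$ we are given a finite set of steps, finitely many standard arcs $J_\nu$ of later generations, and numbers $a_\nu$ with $\sum a_\nu^p<1$. Suppose that every crossing of $J$ contains either one of these steps, or non-overlapping crossings of arcs $J_\nu$ whose coefficients add up to at least $1$. Then $M_p<\infty$. To see this, put weight $1$ on the given steps, weight $a_\nu$ on those given for $J_\nu$, and so on, and take the supremum. The mass is bounded by a geometric series. Every crossing has cost at least $1$, by induction on the number of generations it reaches beyond $J$.

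A maximal deep arc contains at least $n/C$ disjoint standard arcs. By Lemma \ref{cross}(1), we may therefore use at most $K\ell^2$ arcs with $a_\nu=C/n$. This gives $M_{p_+}<\infty$.

Suppose that $M_{p_-}<\infty$. Take $Y_0=P$ and two opposite standard arcs of $P$. A truncated weighted distance gives a function $f$ of finite energy, equal to $0$ and $1$ on the tubes of the two complementary arcs. Every $S^kf$ keeps these values at the midpoints of those arcs. But $\|\Delta_{f'}\|\le Cn\|\nabla f'\|$ for all $f'$, and $K^{(5\eta-1)/p_-}\le n^{-1-\eta/2}$. So Proposition \ref{smooth} gives $\|\nabla S^kf\|\to0$, a contradiction.

Next we show that finiteness of $M_p$ is an open condition. Let $\rho$ be an admissible weight of finite mass for $J$. For a polygon $P'$ with $i(P')=i$, let $a(P')$ be the sum of $\rho$ over the edges of its outer arc. Then $\sum a(P')^p\to0$ as $i\to\infty$. A crossing of $J$ that avoids the finite complex $Y_{j+i-1}$ projects to a path in $L_{j+i}$. After reduction this path is still a crossing of $J$, so it has cost at least $1$. It is covered by the outer arcs of the polygons whose middle arcs it traverses, and of two more. So for large $i$ the criterion holds for the exits, with coefficients $2a(P')$. It then also holds for slightly smaller $p$.

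Let $Q$ be the infimum of the $p$ with $M_p<\infty$. We have shown that $M_Q=\infty$. If $M_p$ stayed bounded along a sequence $p\downarrow Q$, a pointwise limit of weights would give $M_Q<\infty$.
\end{proof}

From now on $p>Q$ is close to $Q$, unless we specify $p_1$. In particular $p\le p_+$ and $M\ge4K$.

\subsection*{Thin sets}
Let $J$ be a standard arc of $P$, and let $x$ be a deep vertex of $P$ within $40s$ of $J$. Let $f$ be a function and $t>0$. Put $G=G_f(P)$, computed with any exponent $p'\in[p,p_1]$.

\begin{lemma}\label{stop}
There is a constant $C_0$ such that, if $C_0G\le t$, there is a set $\cT$ of descendants of $J$ with the following properties. Call an arc \emph{live} if it is $J$, or the exit of a descendant with no ancestor in $\cT$, itself included.
\begin{enumerate}
\item $\sum_{P'\in\cT}2^{-p\,i(P')}\le K(C_0G/t)^{Dp}$.
\item $|f-f(x)|\le t$ within distance $r$ of every live arc.
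\item For any $F$, a crossing of a live arc $J'$ contains non-overlapping crossings of arcs $J_\nu$ with $\sum2^{-i(J_\nu)}\ge2^{-i(J')}$. Each $J_\nu$ is either the exit of a member of $\cT$, or a live arc touched by its crossing.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $y\in U(P)$ \emph{steep} if $\nabla f(y)>\lambda^{i(y)}t/C_0$. No vertex of $P$ is steep. The \emph{stem} of a descendant is its attaching arc, together with its outer arc up to the end of the exit. Let $\cT$ consist of the descendants whose stem contains a steep vertex. Stems have length at most $32s$, so (2) follows by summing a geometric series, if $C_0$ is large.

A vertex lies in at most $K$ polygons, and $2^{-p/D}\le\lambda^{2p'}$. Therefore
$$\sum_{\cT}2^{-pi}\le K\Big(\sum_{y\text{ steep}}\lambda^{2p'i(y)}\Big)^D\le K(C_0G/t)^{Dp'},$$
which gives (1). By Lemma \ref{cross}(1), applied to the two halves of a standard arc, a crossing that does not touch it contains two non-overlapping crossings of exits of children. Repeating this gives (3). The process ends because a crossing meets finitely many generations.
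\end{proof}

\begin{corollary}\label{thin}
Let $A\subset U(P)$. Let $A_0$ be the set of $y\in A$ that lie within $r$ of $J$ or of the exit of a descendant, and satisfy $|f(y)-f(x)|\le t$. Put
$$\mu=M\min\{1,(C_0G/t)^{Dp}\}+\sum_{y\in A_0}2^{-p\,i(y)}.$$
\begin{enumerate}
\item The crossings of $J$ with all their vertices in $A$ have modulus at most $K\mu$.
\item Let $J'\subset J$ have length at least $2^{-k}s$, where $k\ge1$, and suppose that $i(\cdot)>k+2$ on $A$. Then the crossings of $J'$ by chains in $A$ have modulus at most $K^{O(k)}\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We may assume $C_0G\le t$. For $P'\in\cT$, multiply a nearly optimal weight for its exit by $2^{-i(P')}$. For $y\in A_0$, put weight $2^{1-i(y)}$ on the steps at $y$. By Lemma \ref{stop}, the supremum of these weights is admissible and has the required mass.

(2) By Lemma \ref{cross} and (G1), each such crossing contains a crossing of the exit of a descendant with $i(\cdot)\le k+2$. There are $K^{O(k)}$ such exits. If they are all live, multiply the weight from (1) by $2^{k+2}$. Otherwise, or if $C_0G>t$, we have $\mu\ge K^{-O(k)}M$, and subadditivity suffices.
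\end{proof}

\section{A Sobolev inequality at the critical exponent}\label{s-sob}

As $p\downarrow Q$, the cost $M$ of cutting the most expensive tube tends to infinity. We show that no function can vary at a much lower price.

\begin{theorem}\label{sobolev}
Let $\Omega$ be saturated. Let $f$ be defined on $\Omega^+$, with finite energy $E$ on the steps having an endpoint in $\Omega$. Then some $\bar f=S^kf$ satisfies
$$\sn{\nabla\bar f}^p\le K^{O(1)}E/M,\qquad\sn{\bar f-f}^p\le K^{O(1)}E .$$
\end{theorem}

Call a polygon $P$ \emph{conductive} if, for the base $Y_0=P$, it has a deep arc of length at least $\ell-22s$ and modulus at least $K^{-3}M$. This depends only on its relator. Let $\mathcal C$ be the set of conductive polygons.

\begin{lemma}\label{many}
At least $K^{1-8\eta}$ relators are conductive.
\end{lemma}

\begin{proof}
Let $J$ be a standard arc with $\Mod(J)=M$. By Lemma \ref{cross}(1), $M$ is at most $K$ plus the sum of the moduli of the maximal deep arcs of the children. Each of these arcs contains at least $n/C$ disjoint standard arcs, so it has modulus at most $(n/C)^{1-p}M$. The non-conductive children contribute at most $M/K$ in total. Hence there are at least $\frac12(n/C)^{p-1}\ge K^{1-7\eta}$ conductive children, because $p\ge p_-$. One relator accounts for at most $\ell^2$ of them.
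\end{proof}

\begin{lemma}\label{conduct}
For $f$ as in Theorem \ref{sobolev} and any other function $f'$ on $\Omega^+$,
$$\sn{\Delta_{f'}1_{\mathcal C}}\le Cn^\eta\sn{\nabla f'}+(K^{O(1)}/M)^{1/p}\big(E^{1/p}+\sn{f'-f}\big).$$
\end{lemma}

\begin{proof}
Let $P\in\mathcal C$ belong to $\Omega$, and put $G=G_{f'}(P)$. The arc between its marks consists of at most two arcs of length at least $40s$ and modulus at least $K^{-3}M$, and a remainder of length $O(s)$. On the remainder $f'$ varies by at most $CG$. Let $J$ be one of the long arcs, with ends $x_1,x_2$. Suppose that $\Delta=|f'(x_1)-f'(x_2)|>n^\eta G$.

A crossing of $J$ contains crossings of the standard arcs at its two ends. Either $|f-f'(x_k)|>\Delta/3$ at all vertices of the one at some $x_k$, or $f$ varies by at least $\Delta/3$ on the crossing. Apply Corollary \ref{thin}(1) to $f'$ with $t=\Delta/6$. If $E_P$ is the energy of $f$ on $U(P)$, we get
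$$K^{-3}M\le2KM(Cn^{-\eta})^{Dp}+\frac{K^{O(1)}}{\Delta^p}\Big(E_P+\sum_{y\in U(P)}2^{-p\,i(y)}|f(y)-f'(y)|^p\Big).$$
As $D$ is large, the first term on the right is at most $\frac12K^{-3}M$. Solve for $\Delta^p$, sum over one generation, and use \eqref{Gbound}.
\end{proof}

The conductive relators might avoid many words, so we cannot apply Proposition \ref{smooth} to $\mathcal C$. We use instead polygons that are lined with conductive children. Define $\beta$ by $\beta^{\lfloor\ell/3R\rfloor}=K^{-9\eta}$, and put $\ell_0=\ell-4R$.

\begin{lemma}\label{words}
Let $\cS$ be a set of at least $\beta q^{3R}$ reduced words of length $3R$, closed under inversion. There is a set $\cW(\cS)$ of at least $K^{-57\eta}q^{\ell_0}$ reduced words of length $\ell_0$ with the following property. For each $W\in\cW(\cS)$ there is a random sequence $h_1,w_1,h_2,\dots,w_\nu,h_{\nu+1}$ of words of length $R$, with $\nu\le2\ell/R$, such that:
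\begin{enumerate}
\item each concatenation $h_k^{-1}w_kh_{k+1}$ belongs to $\cS$;
\item fewer than $R/4$ letters of $w_k$ cancel in $w_kw_{k+1}$, and the reduced form of $w_1\cdots w_\nu$ begins with $W$;
\item $\PP(h_k=h)\le K^{57\eta}q^{-R}$ for all $k$ and $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the symmetric graph on the reduced words of length $R$, with an edge from $h$ to $h'$ for each $h^{-1}wh'\in\cS$. Repeatedly delete vertices of out-degree less than $\beta q^{2R}/4$. Not all edges disappear, so at least $\beta q^R/8$ vertices remain.

Start at a u  niformly chosen remaining vertex and take a random walk. At each move choose uniformly among the edges with cancellation less than $R/4$. There are at least $\beta q^{2R}/8$ of them. Stop when the reduced product has length at least $\ell_0$, and let $W$ be its first $\ell_0$ letters. Each move adds at least $R/2$ letters, so $\nu\le2\ell/R$.

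A trajectory with $\nu$ moves has probability at most $(8/\beta)^{\nu+1}q^{-R-2R\nu}$. Given $W$ and $\nu$, it is determined by the cancellation lengths, by at most $\nu R-\ell_0$ further letters of the $w_k$, and by the $h_k$. This leaves at most $(4\ell)^{\nu+1}q^{\nu R-\ell_0}q^{R(\nu+1)}$ trajectories. Since $\beta^{-\nu-1}\le K^{55\eta}$, each $W$ has probability at most $K^{56\eta}q^{-\ell_0}$. Prescribing one $h_k$ as well multiplies this bound by $q^{-R}$.

Let $\cW(\cS)$ consist of the words with probability at least $q^{-\ell_0}/4$. Their total probability is at least $2/3$, which gives the lower bound on their number. Conditioning on $W$ gives (3).
\end{proof}

We can now specify the sets in (R4). For each set $\cS$ of reduced words of length $3R$, take the words whose first $\lfloor\ell/3R\rfloor$ blocks of length $3R$ lie in $\cS$. For each $\cS$ as in Lemma \ref{words}, and each reduced $w$ with $|w|\le2R+r$, take also the words that begin with $w$ and have a word of $\cW(\cS)$ in positions $3R+1,\dots,\ell-R$. These sets do not depend on the presentation. There are fewer than $\exp(K^{1/2})$ of them, since $q^{3R}\le K^{0.3}$.

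\begin{proof}[Proof of Theorem \ref{sobolev}]
Let $\cS$ be the set of subwords of length $3R$ of the conductive relators and their inverses. By Lemma \ref{many} and (R4), $|\cS|\ge\beta q^{3R}$. Let $\cU$ be the set of polygons whose middle arc lies in a boundary arc labelled by a word of $\cW(\cS)$. Consider a geodesic $[x',y']$ as in Lemma \ref{pairs}, with label $w$. By (R4), at least $K^{1-60\eta}q^{-|w|}$ relators lie in the set attached to $\cS$ and $w$. They give distinct polygons containing $[x',y']$. These lie in $\cU$, since $[x',y']$ meets their attaching arcs and $4R<s$. So Proposition \ref{smooth} applies with $\epsilon=60\eta$.

Let $f'=S^kf$, and let $P\in\cU$ belong to $\Omega$. Read the random sequence of Lemma \ref{words} from the beginning of the arc labelled $W$. Let $v_k$ be the vertex reached by $w_1\cdots w_{k-1}h_k$. Keep the indices for which the uncancelled part of $w_k$ lies between the marks of $P$. The vertex $v_k$ is the end of an ascending path from $P$ whose last $R$ letters are $h_k$. The geodesic $[v_k,v_{k+1}]$ has its label in $\cS$, so it lies in a conductive polygon $P_k$. This polygon is of the next generation and belongs to $\Omega$. We have
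$$|f'(v_k)-f'(v_{k+1})|\le\Delta_{f'}(P_k)+C\max\nabla f',$$
where the maximum is over the paths in $P_k$ from $v_k$ and $v_{k+1}$ to its marks.

A given vertex of these paths, or a given $P_k$, is compatible with at most $\ell$ values of $h_k$ or $h_{k+1}$. So it occurs with probability at most $K^{59\eta-0.1}$. It also determines $P$. There are at most $Cn$ indices, and the first and last $v_k$ are within $4R$ of the marks of $P$. Taking $p$-th moments and summing over one generation, we obtain
$$\sn{\Delta_{f'}1_{\cU}}\le C\sn{\nabla f'}+CnK^{(59\eta-0.1)/p}\big(\sn{\nabla f'}+\sn{\Delta_{f'}1_{\mathcal C}}\big).$$
Combine this with Proposition \ref{smooth} and Lemma \ref{conduct}. Since $K^{1/p}\ge n^{0.99}$, we have $n^{1+\eta}K^{(123\eta-1.1)/p}\le n^{-0.07}$. Therefore
$$\sn{\nabla Sf'}\le\tfrac14\sn{\nabla f'}+(K^{O(1)}/M)^{1/p}\big(E^{1/p}+\sn{f'-f}\big).$$
As $\sn{\nabla f}^p\le2E$, Lemma \ref{iterate} completes the proof.
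\end{proof}

\section{Removing filaments}\label{s-fil}

Here we compare the value of a function at a mark with its values at infinity on the cycles through that polygon. Let $Y_0$ be a vertex, and let $f$ be a bounded real function of finite energy. For a mark $z$ of $P$, put
$$h_f(z)=\sup\{\dist(f(z),A_f(\zeta)):\zeta\in\cZ,\ P\in\zeta\}.$$
Call $z$ \emph{exceptional} if $h_f(z)>4n^\eta G_f(P)$.

\begin{theorem}\label{filament}
For $p$ close enough to $Q$, independently of $f$, the sum of $h_f(z)^p$ over the exceptional marks is at most $C_\Gamma E(f)/M$. Consequently $\|h_f\|\le Cn^\eta\|\nabla f\|$.
\end{theorem}

\begin{proof}
The second assertion follows from the first, from \eqref{Gbound} and from Proposition \ref{critical}. Write $f^\circ$ for the given function, and $J(z)$ for the standard arc centred at a mark $z$. A \emph{flattening at $z$} changes a function only on $U(J(z))$, moving each value towards $f^\circ(z)$ and not beyond it. Fix finitely many exceptional marks, and treat them in order of decreasing generation. It suffices to find, at each of them, a flattening of the current function $f$ that lowers its energy by $Mh_{f^\circ}(z)^p/C_\Gamma$.

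Let $z$ be the mark being treated, $P$ its polygon, and $J=J(z)$. Normalize so that $f^\circ(z)=0$ and $h_{f^\circ}(z)=4$. Then $G_{f^\circ}(P)\le n^{-\eta}$. The current function has two properties.
\begin{itemize}
\item[(a)] $f=f^\circ$ within distance $r$ of $J$ and of the exits of its descendants.
\item[(b)] $|f(y)|\le n\lambda^{-i(y)}$ if $y$ projects within $11s$ of $z$.
\end{itemize}
In each later generation, the vertices in (a) project to points of depth less than $40s$, so no earlier flattening has affected them. The bound (b) holds for $f^\circ$ on the vertices projecting within $20s$ of $z$, since the descending path needs only $Cn$ steps in each generation. An earlier flattening moves $f(y)$ towards the value of $f^\circ$ at one of these vertices, of generation at most that of $y$. So (b) persists.

\emph{Step 1: the filament.}
Choose a cycle $\zeta\ni P$ such that $A_{f^\circ}(\zeta)$ misses $[-3,3]$. It contains a second polygon through an edge of $P$ at $z$. It contains two distinct children of the exit of that polygon, two children of each of their exits, and so on. Level $i$ of this binary tree consists of $2^i$ distinct polygons, all projecting within $2s$ of $z$. After a change of sign, we may assume that for infinitely many $i$, at least half of their exits begin at a vertex where $f^\circ>3$.

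We will choose an integer $k_1$, then an integer $i_1\ge2k_1+10$ and a number $c>0$, all depending only on $\Gamma$. Suppose that no flattening lowers the energy by $cM$. Replace $f$ by $\min(f,0)$ on the vertices of $U(J)$ with $i(\cdot)\le i_1$. By (b) this adds at most $C_\Gamma$ to the energy, which is less than $cM$ for $p$ close to $Q$. So no flattening of the new $f$ lowers its energy by $2cM$.

\emph{Step 2: truncations.}
For $0\le k\le k_1+1$, let $a_k=2-2^{-k}$, and let $J_k$ be the arc of radius $(5+2^{2-k})s$ about $z$. For $k\le k_1$ we construct a function $v_k\ge0$, supported in $U(J_k)$ and equal to $(f-a_k)_+$ on $U(J_{k+1})$.

Starting from the inside, divide $J_k\setminus J_{k+1}$ into \emph{rings} numbered $\nu=0,1,\dots$, where ring $\nu$ is a pair of arcs of length $2^{-k-\nu}s$. Let $\Theta\ge n^2$ be such that $\Theta^p$ is a sufficiently large absolute power of $K$. Put $b_0=a_k$, and $b_\nu=\Theta^\nu$ for $\nu\ge1$. Let $A_\nu$ be the set of vertices that project to ring $\nu$ and have $f>b_\nu$. By Step 1 and (b),
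\begin{equation}\label{deep}
i(y)>i_1\quad\text{and}\quad2^{i(y)}\ge\Theta^{2\nu}\qquad(y\in A_\nu).
\end{equation}
In particular $i(y)>k+\nu+4$. So the projection of a step at $y$ has length less than $2^{-k-\nu}s/6$.

Let $\rho_\nu$ be an admissible weight for the crossings of the middle thirds of ring $\nu$ by chains in $A_\nu$. On $A_\nu$, let $\xi$ be the minimum of $1$ and the $\rho_\nu$-distance, within $A_\nu$, to the vertices projecting to the inner thirds. Then $\xi=1$ at the vertices projecting to the outer thirds. Put
$$v_k=\big(f-b_\nu-(b_{\nu+1}-b_\nu)\xi\big)_+\quad\text{on }A_\nu .$$
Put $v_k=(f-a_k)_+$ on $U(J_{k+1})$, and $v_k=0$ elsewhere. Then $f-v_k$ is a flattening.

Let $xy$ be a step with $v_k(x)>0$. We can write $v_k=(f-b)_+$ at both $x$ and $y$, where $b(x)=b(y)$ unless both lie in the same $A_\nu$, and $|b(x)-b(y)|\le b_{\nu+1}\rho_\nu(xy)$ in that case. Indeed, if $y$ projects to the same ring as $x$ but is not in $A_\nu$, take $b(y)=b(x)$. If the step passes from one ring to the next, or from $J_{k+1}$ to ring $0$, it stays where the level is constant. By convexity, the energies of $\min(f,b)$ and $\max(f,b)$ on the step add up to at most those of $f$ and $b$. Since $f-v_k=\min(f,b)$ and $v_k=\max(f,b)-b$,
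$$E(f-v_k)+2^{-p}E(v_k)\le E(f)+2\sum_\nu\Theta^{p(\nu+1)}\|\rho_\nu\|^p .$$
So $e_k=E(v_k)/M$ satisfies
\begin{equation}\label{ek}
e_k\le2^{p+1}\Big(c+\sum_\nu\Theta^{p(\nu+1)}\|\rho_\nu\|^p/M\Big).
\end{equation}

\emph{Step 3: iteration.}
We choose the $\rho_\nu$ by Corollary \ref{thin}(2), with $A=A_\nu$. For $k=0$, use the function $f^\circ$, with $x=z$ and $t=\Theta^\nu$. By (a), the sum in the definition of $\mu$ is empty. Thus $\|\rho_\nu\|^p\le K^{O(\nu+1)}(Cn^{-\eta}\Theta^{-\nu})^{Dp}M$, and
$$e_0\le2^{p+1}c+K^{O(1)-\eta D/2}.$$

For $k\ge1$, let $v=v_{k-1}$, and let $\bar v$ be given by Theorem \ref{sobolev}. Let $x\in P$ be at distance $20s$ from $z$. Then $v$ vanishes at all vertices above $x$, so $\bar v(x)=0$. Use the function $\bar v$, with $t=2^{-k-1}\Theta^\nu$. We have $G_{\bar v}(P)^p\le K^{O(1)}e_{k-1}$. On $A_\nu$ we have $v>2t$, so $|v-\bar v|>t$ at the vertices counted in $\mu$. Theorem \ref{sobolev} and \eqref{deep} bound their contribution. Using also $\min(1,X^D)\le X^2$, we get
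$$\|\rho_\nu\|^p/M\le K^{O(k+\nu)}\Theta^{-2p\nu}\big(e_{k-1}^2+2^{-pi_1/2}e_{k-1}\big).$$
By the choice of $\Theta$ the series in \eqref{ek} converges, and
$$e_k\le2^{p+1}c+K^{Bk}\big(e_{k-1}^2+2^{-pi_1/2}e_{k-1}\big)$$
for an absolute constant $B$. The recursion $x_k=K^{Bk}x_{k-1}^2$ with $x_0\le K^{-3B}$ gives $x_k\le K^{-B(k+3)}$. Since $D$ is large, we can therefore make $e_{k_1}$ smaller than any given positive number. To do so, first take $k_1$ large, then $i_1$ large and $c$ small.

\emph{Step 4: conclusion.}
Let $v=v_{k_1}$, with $\bar v$ and $x$ as above. Follow a uniformly random branch of the binary tree of Step 1 along the stems. A vertex lies in at most $K$ polygons. So the mean increment of $\bar v$ at level $i$ is at most $C(2^{-i}K)^{1/p}\sn{\nabla\bar v}$. At every level, the mean of $\bar v$ over the initial vertices of the exits is therefore at most $C_\Gamma e_{k_1}^{1/p}$, where $C_\Gamma$ does not depend on $k_1$, $i_1$ or $c$. Arrange that this is less than $1/4$. For infinitely many levels, $v\ge1$ at half of these vertices. This contradicts $\bar v\sim v$.
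\end{proof}

\section{The action of quasi-isometries on $\ell_p$-cohomology}\label{s-action}

We construct a family of cycles on which a given function varies little, and deduce bounds that are uniform over all quasi-isometries.

For every $i\ge0$ and every vertex $x$, choose $\sigma_i(x)\in\cD(x)$. For every step $xy$, choose a polygon containing $[\sigma_i(x),\sigma_i(y)]$, which is possible by (R2). Cut the rest of its boundary into at most $Cn$ steps, the \emph{successors} of $xy$ at stage $i$. Start with an edge $e$ at stage $0$ and repeatedly pass to successors. Let $\Psi(e)$ be the sum modulo $2$ of all the polygons used, counted with multiplicity.

By Lemma \ref{pairs}, the endpoints of the steps at stage $i$ lie above the ends of $e$, at distance at least $iR$. So $\Psi(e)$ is well defined, and each polygon occurs in finitely many $\Psi(e)$. Put
$$\zeta_P=P+\sum_{e\subset\partial P}\Psi(e).$$
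Along a closed chain, the geodesics $[x,y]$ and $[\sigma_i(x),\sigma_i(y)]$ have the same sum modulo $2$. So the boundaries of the partial sums go to infinity, and $\zeta_P\in\cZ$. Every vertex of $\zeta_P$ is within $r$ of a vertex above a vertex of $P$.

\begin{lemma}\label{span}
\begin{enumerate}
\item If a functional vanishes on $\zeta_P$ for all $P$ outside a set $\mathcal B$, then it lies in the span of the $[P]$ with $P\in\mathcal B$.
\item For bounded real $f$ of finite energy, the choices can be made so that $\sum_P(\diam A_f(\zeta_P))^p\le K^{O(1)}E(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the finite set $c$ define the functional, and put $\omega(e)=|c\cap\Psi(e)|\bmod2$. Then $\omega$ is finitely supported. The value of $c+\delta\omega$ at $P$ is the value of the functional on $\zeta_P$. So $c+\delta\omega$ is supported in $\mathcal B$.

(2) Choose the $\sigma_i(x)$ independently and uniformly. If a given step is a successor of $xy$, then a fixed one of its ends lies above $\sigma_i(x)$ or $\sigma_i(y)$, within distance $\ell$. The sum over all $xy$ of the probability of this event is at most $q^{2r-R}$ times a polynomial in $\ell$, and so at most $K^{-1/20}$.

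Let $Z_i(P)$ be the set of endpoints of the steps at stage $i$ arising from $\partial P$. It follows that a given vertex lies in $Z_i(P)$ for at most $K^{2-i/20}$ polygons $P$ on average. Let $g(y)$ be the maximum of $\nabla f$ within distance $R$ of $y$, so that $\|g\|^p\le KE(f)$. Then
$$\diam A_f(\zeta_P)\le Cn\sum_{i\ge0}\ \max_{Z_i(P)}g .$$
By Minkowski's inequality, the sum in (2) has expectation at most $K^{O(1)}E(f)$.
\end{proof}

\begin{theorem}\label{uniform}
Let $p$ be as in Theorem \ref{filament}. For every quasi-isometry $F$ and every bounded real $f$ of finite energy, some $f'=S^k(f\circ F)$ satisfies
$$E(f')\le K^{O(1)}E(f),\qquad\|f'-f\circ F\|^p\le C_FE(f).$$
\end{theorem}

\begin{proof}
Choose the $\zeta_P$ as in Lemma \ref{span}(2), and put
$$\tau(P')=\inf\{\diam A_f(\zeta_P):P'\in\bar F_*\zeta_P\}.$$
If $\tau(P')>t$, then by Lemma \ref{span}(1) the functional $\bar F^*[P']$ lies in the span of the $[P]$ with $\diam A_f(\zeta_P)>t$. By \eqref{rank}, there are at most $K^2$ times as many such $P'$ as such $P$. Hence $\|\tau\|^p\le K^{O(1)}E(f)$.

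Let $f'=S^k(f\circ F)$. By \eqref{natural}, $A_{f'}(\bar F_*\zeta_P)\subset A_f(\zeta_P)$. If $z_1,z_2$ are the marks of $P'$, it follows that
$$\Delta_{f'}(P')\le\tau(P')+h_{f'}(z_1)+h_{f'}(z_2).$$
Proposition \ref{smooth} and Theorem \ref{filament} now give $\|\nabla Sf'\|\le\frac14\|\nabla f'\|+\|\tau\|$. Since $E(f\circ F)\le C_FE(f)$, Lemma \ref{iterate} applies.
\end{proof}

\begin{corollary}\label{moddist}
For every standard arc $J$, the crossings of $J$ defined using $F$ have modulus at most $K^{O(1)}M+C_F$.
\end{corollary}

\begin{proof}
Take the polygon of $J$ as the base, and identify $J$ with $[0,20]$ in units of $s$. By Lemma \ref{cross}(1), an arc of length $5s$ has modulus at most $K+K^2M$. So there is a function $0\le f\le1$, of energy at most $K^3M$, which equals $1$ on $U([8,12])$ and $0$ outside $U([3,17])$. Let $f'$ be given by Theorem \ref{uniform}. It also takes values in $[0,1]$.

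Let $0\le\xi\le1$ be a piecewise linear function of the projection, equal to $1$ on $[9,11]$ and outside $[1,19]$, and to $0$ on $[2,8.5]\cup[11.5,18]$. Put
$$\phi=f'+(\xi\circ F)(f\circ F-f').$$
Call a step \emph{shallow} if its image meets $Y_i$, where $i$ is large in terms of $C_F$. On any other step, $\xi\circ F$ changes by at most $C_F10^{-i}$, and $f\circ F$ is constant unless $\xi\circ F$ vanishes at both ends. By the two bounds in Theorem \ref{uniform}, $E(\phi)\le K^{O(1)}M+C_F$.

A crossing that meets no shallow step has a vertex where $\phi=0$ and one where $\phi=1$. Every crossing lasts at least $1/C_F$. So we obtain an admissible weight from the increments of $\phi$, by putting weight $C_F$ on the shallow steps and the steps adjacent to them.
\end{proof}

\section{Quasi-isometric rigidity}\label{s-rigidity}

Fix a quasi-isometry $F$ and a polygon $P_0$. We will find a polygon $P'$ with $F^*[P']=[P_0]$. In the source of $F$ we use the base $Y_0=P_0$, with any choice of the cycles $\zeta_P$. In the target we use a base vertex.

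\subsection*{A circle-valued function}
Let $u$ wind once around $\TT$ along $\partial P_0$, at constant speed. Extend it by induction on the generation. Make it constant on each hair and its hair tree. On each middle arc, interpolate linearly along the shorter arc of $\TT$. The increment of $u$ on an edge outside $Y_{j-1}$ is then at most $(C/n)^j/\ell$. So $w_u=[P_0]$. Since $Y_j$ has at most $K^{2j}$ polygons, $\nabla u\in\ell_{p_1}$.

Let $P$ have generation $j\ge1$. Let $\Omega_P$ be the smallest saturated set containing the $r$-neighbourhood of the vertices above $\partial P$. It contains all vertices of $\zeta_P$.

\begin{lemma}\label{osc}
We have $\diam u(\Omega_P^+)\le\theta(P)$, where $\theta(P)=n^{-\max(1,j-3)/2}$.
\end{lemma}

\begin{proof}
A vertex of $\Omega_P^+$ is joined to $P$ by a path that ascends, except on segments of length at most $r$. All these segments but the first two are preceded by $R$ ascending edges. By (G1) and (G3), the path stays in generations $\ge j-3$. After $k$ edges its height has grown by at least $k/2-4r$. So it has at most $8r$ edges in $Y_0$, and at most $3i\ell$ edges in $Y_i$ for $i\ge1$. Sum the increments of $u$ along this path and along $P$.
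\end{proof}

\begin{proposition}\label{visible}
Let $f\sim u\circ\bar F$ with $\nabla f\in\ell_{p_1}$, and compute $G_f$ with the exponent $p_1$. Suppose that $P\ne P_0$ and $P'\in F_*\zeta_P$. Then the values of $f$ at any two deep vertices of $P'$ differ by at most $\theta(P)+2n^\eta G_f(P')$.
\end{proposition}

\begin{proof}
Write $\Omega=\Omega_P$, and let $x$ be a deep vertex of $P'$. By Lemma \ref{osc}, it suffices to rule out that $\dist(f(x),u(\Omega^+))>t$ for some $t>n^\eta G_f(P')$. Suppose this holds. We keep all these data fixed and let $p\downarrow Q$. The finite sets of steps mentioned below do not depend on $p$.

Let $J\ni x$ be a standard arc of $P'$, and apply Lemma \ref{stop}. Since $f\circ F\sim u$, only finitely many steps in $\Omega^+$ have an image meeting a vertex where $|f-f(x)|\le t$. These include all steps whose image meets a live arc. Put a large weight on them and on the adjacent steps. For each $P''\in\cT$, multiply the weight of Corollary \ref{moddist} for its exit by $2^{-i(P'')}$. The supremum $\rho$ of these weights is admissible for the $F$-crossings of $J$ by chains in $\Omega^+$, and
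\begin{equation}\label{small}
\|\rho\|^p\le\big(K^{O(1)}(Cn^{-\eta})^{Dp}+o(1)\big)M .
\end{equation}

Let $\psi:X^{(1)}\to\TT$ be the projection to $J\cong[0,1]$ on $U(J)$, and $0$ elsewhere. It winds once around $P'$, and does not wind around any other polygon. Let $y\in\Omega^+$ be such that $F(y)$ projects to the interior of $J$. Consider the time intervals of chains in $\Omega^+$ that end at $y$, and whose projection starts at $0$ and stays in $J$. Let $\chi(y)$ be the minimum of $1$ and their infimal cost. Put $\phi(y)=\chi(y)-\psi(F(y))$, with $\psi(F(y))$ taken in $(0,1)$. At the other vertices of $\Omega^+$, put $\chi=\phi=0$.

On each step, let $\omega$ be the variation of $\psi$ along its image, plus the increment of $\phi$. This agrees modulo $1$ with the increment of $\chi$. Only finitely many steps contain a whole crossing of $J$, and on all others $|\omega|\le2\rho$. This is clear if the projection of the image stays in the interior of $J$. Otherwise an endpoint $y$ contributes $\pm\chi(y)$ or $\pm(1-\chi(y))$, according as the projection issuing from it first reaches $0$ or $1$. Both are at most $\rho$ in absolute value, the second by admissibility.

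Regard $\chi$ as $\TT$-valued. We may compute its winding with $\omega$, so
$$w_\chi(\zeta_P)=[P'](F_*\zeta_P)=1 .$$
On the other hand, $D$ is large. So Theorem \ref{sobolev} and \eqref{small} give, for $p$ close to $Q$, a function $\bar\chi\sim\chi$ with $\nabla\bar\chi\le n^{-2}$ throughout $\Omega$. On each polygon of $\zeta_P$ it varies by at most $C/n$, so it does not wind. Hence $w_\chi(\zeta_P)=w_{\bar\chi}(\zeta_P)=0$, a contradiction.
\end{proof}

\subsection*{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
In this proof the norms, $G$ and $S$ are taken with the exponent $p_1$. Put
$$\tau(P')=\inf\big(\{\tfrac12\}\cup\{\theta(P):P\ne P_0,\ P'\in F_*\zeta_P\}\big).$$
Since $F^*[P']\ne0$, Lemma \ref{span}(1) gives
\begin{equation}\label{top}
\tau(P')>n^{-1/2}\quad\Longrightarrow\quad F^*[P']=[P_0].
\end{equation}
This holds for at most one $P'$. If $\tau(P')>n^{-(j+1)/2}$ with $j\ge1$, then $F^*[P']$ lies in the span of the polygons of $Y_{j+3}$. By \eqref{rank}, there are at most $K^{2j+8}$ such $P'$. As $n^{p_1}=K^{25}$,
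$$\|\tau\|^{p_1}\le1+\sum_{j\ge1}K^{2j+8}n^{-jp_1/2}\le2 .$$

For every $f=S^k(u\circ\bar F)$, Proposition \ref{visible} gives $\Delta_f\le\tau+2n^\eta G_f$. By Proposition \ref{smooth} and \eqref{Gbound},
$$\|\nabla Sf\|\le\tfrac14\|\nabla f\|+Cn^{-0.039}.$$
By Lemma \ref{iterate}, one such $f$ has $\|\nabla f\|\le n^{-1/30}$.

By \eqref{natural}, $w_f=\bar F^*[P_0]\ne0$. So $f$, interpolated by shortest arcs, has nonzero degree on the boundary of some polygon $P'$. It varies by at most $Cn^{-1/30}$ on the part of $\partial P'$ that is not deep. Hence its values at some two deep vertices differ by at least $1/3$. Proposition \ref{visible} gives $\tau(P')\ge1/3-Cn^{\eta-1/30}\ge1/4$. By \eqref{top}, $F^*[P']=[P_0]$.

This holds for every $P_0$, and also for $\bar F$ in place of $F$. So $F^*$ permutes the functionals $[P]$, and Proposition \ref{permute} applies. The translation is unique, because a torsion-free non-elementary hyperbolic group acts faithfully on its boundary.
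\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Lambda$ be quasi-isometric to $\Gamma$. Its left translations induce quasi-isometries of $\Gamma$ with uniform constants. By Theorem \ref{main} they are uniformly close to unique translations. This defines a homomorphism $\Lambda\to\Gamma$ which is a quasi-isometry, and (1) follows.

A quasi-M\"obius homeomorphism of $\partial\Gamma$ extends to a quasi-isometry \cite{Pau}. An isomorphism between finite index subgroups is a quasi-isometry, and it acts on its domain as conjugation by the corresponding element of $\QI(\Gamma)=\Gamma$. This gives (2). Finally, (3) holds because quasi-isometric groups have isomorphic quasi-isometry groups.
\end{proof}

\end{document}
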